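# The algebraic wake of a driven tracer in an adsorbed monolayer: exact asymptotics without decoupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the stationary density far behind a tracer pulled through a two-dimensional hard-core lattice gas. The derivation is rigorous, uses no closure approximation, and covers every force and every coverage below one. When the particle number is conserved, the perturbation at distance $n$ is $n^{-3/2}$ times the second derivative of a transverse Gaussian, with an error $n^{-5/2}$ up to logarithms. The width of the Gaussian involves the exact velocity and transverse diffusivity of the tracer. The amplitude describes a depletion at low coverage and can vanish only at isolated coverages. The same formula gives the crossover to exponential decay caused by weak exchanges with a vapor.

&nbsp;

A probe dragged through a layer of mobile particles leaves a disturbed region behind it. The range of this wake determines how long the layer remembers the probe, and at what distance two probes influence each other. It is a basic quantity in surface friction and in active microrheology.

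Bénichou, Cazabat, De Coninck, Moreau and Oshanin [1,2] treated this problem for a Langmuir monolayer by factorizing the tracer–particle–particle correlations. Along with a Stokes formula, they predicted that in a closed layer the deficit behind the tracer decays as the power $-3/2$ of the distance. The analysis has since been extended to strips [3], soft colloids [4] and displacement–density correlations [5], again by factorization or linearization. Exact results concern single files [6,7], linear response in three or more dimensions [8], or walkers that do not act back on the gas [9]. To our knowledge the algebraic wake has not been established at any fixed positive density.

In this Letter we derive it from the many-body dynamics. We first show that the tracer repeatedly leaves behind, for good, every particle and vacancy that it has probed. The far field is then that of an effectively local source, whose total mass vanishes in a closed layer. Finally we show that the leading term does not cancel.

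We use the model of Ref. [1], with lattice spacing one. Each bath particle hops at unit rate to each vacant neighboring site of $\mathbb Z^2$. Particles adsorb on vacant sites at rate $\kappa\rho$ and desorb at rate $\kappa(1-\rho)$, where $0<\rho<1$ and $0\le\kappa\le1$. The closed layer is the case $\kappa=0$.

The tracer, at $R_t=(X_t,Y_t)$, never desorbs. It attempts a hop by a unit vector $e$ at rate $p_e=\gamma\exp(\lambda\, e\cdot e_1)$, and succeeds if the target is vacant. Here $\gamma>0$ and $\lambda=\beta F/2>0$ are arbitrary. Initially $R_0=0$, and the other sites are occupied independently with probability $\rho$.

Let $\rho+h_t(x)$ be the probability that $R_t+x$ is occupied, for $x\ne0$. The stationary profile, velocity and transverse diffusivity are defined as time averages:

$$
\begin{gathered}
h(x)=\lim_{z\downarrow0}z\int_0^\infty e^{-zt}h_t(x)\,dt,\\
(V,\,2D_\perp)=\lim_{z\downarrow0}z^2\int_0^\infty e^{-zt}\,(EX_t,\,EY_t^2)\,dt .
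\end{gathered}\tag{1}
$$

Our result is the following. These limits exist, and $V>0$. Take $V$ and $D=1+D_\perp$ at $\kappa=0$. There are constants $A$ and $A'$, independent of $\kappa$, such that for $n\ge2$, uniformly in $y\in\mathbb Z$ and $\kappa\in[0,1]$,

$$
h(-n,y)=-\frac{1}{n^{3/2}}\Big[A\Big(1-\frac{Vy^2}{2Dn}\Big)+A'\kappa n\Big]
\exp\Big(-\frac{\kappa n}{V}-\frac{Vy^2}{4Dn}\Big)+O\Big(\frac{\ln^Cn}{n^{5/2}}\Big).\tag{2}
$$

In the half-plane $x_1\ge0$, $h$ decays faster than any power. Moreover, with $V_0=2\gamma\sinh\lambda$ and $D_0=1+\gamma$,

$$
\liminf_{\rho\to0}\frac{A}{\rho}\ \ge\ \frac14\Big(\frac{V_0}{\pi D_0}\Big)^{1/2},\tag{3}
$$

and for every $\rho_0<1$ the function $\rho\mapsto A$ has at most finitely many zeros in $(0,\rho_0]$.

In what follows $\rho_0$ is fixed. The positive constants $c,C$ change from line to line and are uniform in $\rho\le\rho_0$ and $\kappa\le1$. We write $|x|$ for the maximum norm and $\psi(t)=t/\ln^2(t+2)$. The symbol $\varepsilon_t$ denotes any quantity bounded in modulus by $Ce^{-c\psi(t)}$.

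We construct the dynamics by stirring [10]. Every site except the tracer's carries a label, of value 1 (particle) or 0 (vacancy), and three kinds of Poisson clock act on the labels:

- Each bond has a clock of unit rate, which interchanges its two labels unless the bond touches the tracer.
- Each label has a clock of rate $\kappa$, which *refreshes* it by redrawing its value with mean $\rho$.
- At each attempted hop the tracer *inspects* the target label, and trades places with it if its value is 0.

A label is *known* if its current value has been inspected. The $i$-th inspection of an unknown label is the $i$-th *disclosure*. It occurs at time $T_i$ and finds the value $\omega_i$. Let $N_t$ and $J_t$ count the disclosures and the tracer's hops up to time $t$.

The $\omega_i$ are independent Bernoulli variables of mean $\rho$, independent of the clocks. Together with the clocks they determine the motion of the tracer and of all labels. Since an unknown label has conditional mean $\rho$,

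$$
h_t(x)=E\sum_i(\omega_i-\rho)\,\chi_i(t,x).\tag{4}
$$

Here $\chi_i(t,x)=1$ if $t\ge T_i$ and the $i$-th disclosed label is at $R_t+x$, not having been refreshed since $T_i$. Otherwise $\chi_i=0$.

A *flow line* is a path that follows all bond clocks, ignoring the tracer. It is a simple random walk, and a label follows a flow line while it is not adjacent to the tracer. The probability that, within the time interval $[0,u]$, some flow line starts from a given box of radius $L\ge1$ and moves a distance $r$ is at most

$$
CL^2(1+u)\,e^{-cr^2/(u+r)}.\tag{5}
$$

To see this, sum the random-walk tail over the initial sites and over the rings of bonds touching the box.

We begin with a bound on the displacement of the tracer. Let $\xi$ be the configuration seen from it, and let $U=\sum_x b(x)(1-\xi_x)$, where $b\ge0$ and $\sum_x b(x)\ln(2+|x|)\le1$. We claim that, for a constant $c_0>0$ independent of $b$,

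$$
E\exp\Big[-\lambda X_t+c_0\Big(J_t+\int_0^tU\,ds\Big)\Big]\le1.\tag{6}
$$

The factor $e^{-\lambda X_t}$ replaces $p_e$ by $\gamma$ in the gain terms of the generator. This makes the generator symmetric in $L^2$ of the Bernoulli measure. Its quadratic form is at most $-\mathcal E(f)$, where

$$
\mathcal E(f)=\tfrac12\sum_{\{x,y\}}\|f^{xy}-f\|^2+\big\|(1-\xi_{e_1})\big(\sqrt{p_{e_1}}\,f-\sqrt{p_{-e_1}}\,f^{e_1}\big)\big\|^2 .\tag{7}
$$

The sum runs over bonds avoiding the origin, and $f^{xy}$, $f^e$ denote $f$ evaluated after an interchange or a tracer hop.

Put $\|f\|_x=\|(1-\xi_x)f\|$. As in the Hoffmann-Ostenhof inequality [11], the triangle inequality gives

$$
\sum_{\{x,y\}}(\|f\|_x-\|f\|_y)^2\le2\mathcal E,\qquad
\sqrt{p_{e_1}}\,\|f\|_{e_1}-\sqrt{p_{-e_1}}\,\|f\|_{-e_1}\le\sqrt{\mathcal E}.
$$

The first bound shows that $\|f\|_{\pm e_1}$ differ by at most $C\sqrt{\mathcal E}$. Since $p_{e_1}>p_{-e_1}$, the second then gives $\|f\|_{e_1}^2\le C\mathcal E$. The effective resistance from $e_1$ to $x$ in the punctured lattice is at most $C\ln(2+|x|)$, so $\|f\|_x^2\le C\ln(2+|x|)\,\mathcal E$.

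The remaining factors in (6) add to the quadratic form at most

$$
(e^{c_0}-1)\gamma\sum_e\|f\|_e\|f\|_{-e}+c_0\sum_xb(x)\|f\|_x^2 .
$$

This is at most $\mathcal E$ for small $c_0$, and the Feynman–Kac formula [12] yields (6).

We use (6) twice. First take $b=c/(t^2\ln t)$ on a box of radius $Ct$. The values of distinct labels are independent stationary two-state chains. Hence, except with probability $Ce^{-ct}$, the labels starting within distance $t$ of the origin stay within $Ct$ of the tracer and include $ct^2$ vacancies throughout $[0,t]$. Then $\int_0^tU\,ds\ge ct/\ln t$.

Apply Markov's inequality at integer times, and a Poisson bound to the hops in between. With $\phi(t)=c_1t/\ln(t+2)$ and $c_1$ small, we obtain

$$
P\big(X_t\ge4\phi(t)\text{ and }|R_t|\le Ct\text{ for all }t\ge u\big)\ge1-\varepsilon_u.\tag{8}
$$

Second, take $b(x)=c|x|^{-13/6}$, a choice that we keep from now on. In the same way, for $T\ge1$ and except with probability $CTe^{-cr}$,

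$$
J_t+\int_0^tU\,ds\le C(X_t+r)\quad\text{for all }t\le T.\tag{9}
$$

Next we show that the tracer is often almost ahead of all known labels. Let $\Pi=\{x\neq0:x_1\le K\}$, and call a time $t$ *clear* if all known labels lie in $R_t+\Pi$. Let $t_n$ be the time of the $n$-th hop. We shall find a constant $K$ and times $\sigma_k$, any two separated by a hop or by a unit of time, such that with probability $1-\varepsilon_n$

$$
t_n\le Cn\ln n,\quad\text{and at least }cn\text{ of the times }\sigma_k\le t_n\text{ are clear.}\tag{10}
$$

The idea is to keep a fictitious wall ahead of the known labels. A stage begun at distance $d$ from the wall typically raises the left side of (9) by $cd$, while the wall moves by only $2d^{5/6}$. The tracer stays behind the wall, so large distances cannot dominate.

Set $\sigma_0=0$ and $W_0=8$. Given $\sigma_k$ and the wall position $W_k$, let $d_k=W_k-X_{\sigma_k}$. At time $\sigma_k$ we *mark* the labels in the strip

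$$
W_k<x_1\le W_k+d_k^{5/6},\qquad |x_2-Y_{\sigma_k}|\le d_k .
$$

Inspected labels are also marked, and marks are permanent. Stage $k$ ends, at time $\sigma_{k+1}$, after a time $d_k^{4/3}$ or after $\lfloor d_k/2\rfloor$ hops, whichever comes first. Let $W_{k+1}$ be the larger of $W_k+2d_k^{5/6}$ and the greatest abscissa of a marked label at that moment. By induction, $d_k\ge8$.

In this argument the past at $\sigma_k$ consists of the clocks and of the values of previously marked labels. The new strip contains no such label, so its values are independent of the past.

Call stage $k$ *bad* if it lasts the full time and, during it, either a label from its strip moves by $d_k/4$ or the fraction of vacancies among those labels falls below $(1-\rho_0)/2$. These labels cannot touch the tracer before moving that far. By (5) and a binomial bound, a bad stage therefore has conditional probability at most $C\exp(-cd_k^{2/3})$.

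A stage that is not bad either contains $\lfloor d_k/2\rfloor$ hops, or has $U\ge cd_k^{11/6-13/6}$ for a time $d_k^{4/3}$. In both cases $J+\int U$ grows by at least $cd_k$.

One estimate controls both the bad stages and the extra advances of the wall. Suppose that for each $k$ and each integer $r\ge1$ we have a stopping time $\sigma_k+\Theta_{k,r}$, where $\Theta_{k,r}$ lies in $[0,r^{8/5}]$ or is infinite. Suppose also that, given the past at $\sigma_k$,

$$
P(\Theta_{k,r}\le u)\le Cr^Ce^{-cr^2/(u+r)}.\tag{11}
$$

A *chain* ending at $m$ is a sequence $(k_i,r_i)_{i\le p}$ with $k_1<\dots<k_p<k_{p+1}=m$ and $\sigma_{k_i}+\Theta_{k_i,r_i}\le\sigma_{k_{i+1}}$. Let $\Lambda_m$ be the supremum of $\sum_i r_i$ over such chains.

For small $\theta>0$ one has $\theta r\le C_1\theta^2u+cr^2/[2(u+r)]$. Thus (11) gives, conditionally on the past,

$$
\sum_r(e^{\theta r}-1)\,E\,e^{-C_1\theta^2\Theta_{k,r}}\le C\theta .
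$$

Expand $\prod_i[1+(e^{\theta r_i}-1)]$ as a sum over subchains, bound it by the sum over all chains, and condition successively from the last link to the first. The durations in a chain add up to at most $\sigma_m$, so

$$
E\,e^{\theta\Lambda_m-C_1\theta^2\sigma_m}\le(1+C\theta)^m .
$$

Choose $T=Cn\ln n$ with $\phi(T)\ge n$, and $\theta=\delta n/T$, where $\delta>0$ is fixed below. Markov's inequality, summed over $m$, shows that with probability $1-\varepsilon_n$

$$
\Lambda_m\le C(m+\delta n)\quad\text{whenever }\sigma_m\le T,\tag{12}
$$

with $C$ independent of $\delta$.

For the first application, put $\Theta_{k,r}=d_k^{4/3}$ if stage $k$ is bad and $r=\lceil d_k\rceil$, and $\Theta_{k,r}=\infty$ otherwise. Then (12) bounds the sum of $d_k$ over bad stages $k<m$.

For the second, let $\Theta_{k,r}$ be the time after $\sigma_k$ needed for some flow line to start within $2d_k$ of $R_{\sigma_k}$ and move by $r$. Set it to infinity if it exceeds $r^{8/5}$ or if $r<d_k^{5/6}$. Then (11) follows from (5). We claim that the total extra advance

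$$
\Xi_m=W_m-W_0-2\sum_{k<m}d_k^{5/6}
$$

is at most $\Lambda_m$.

Indeed, if $\Xi_m>\Xi_{m-1}$, a marked label has abscissa $W_m$ at time $\sigma_m$. Consider the last moment at which it was marked in a strip or was adjacent to the tracer, say in stage $k<m$. Its abscissa was then at most $W_k+d_k^{5/6}$. It has since advanced along a flow line by

$$
r\ge\Xi_m-\Xi_k+\sum_{k\le j<m}d_j^{5/6}.
$$

Also $\sigma_m-\sigma_k\le\sum_{k\le j<m}d_j^{4/3}\le r^{8/5}$. Hence $(k,r)$ is an admissible link, and induction on $m$ proves the claim.

Now put $\Sigma=\sum_{k<m}d_k$ and $\Sigma'=\sum_{k<m}d_k^{5/6}\ge m$. For $\sigma_m\le T$ and large $n$, both $W_m$ and the bad part of $\Sigma$ are at most $C(\Sigma'+\delta n)$. By (9) with $r=\delta n$, the rest of $\Sigma$ is at most $C(W_m+\delta n)$. Therefore $\Sigma\le C_2(\Sigma'+\delta n)$.

Fix $K\ge8$ with $C_2K^{-1/6}\le1/2$. The stages with $d_k>K$ are then absorbed into the left side, leaving $\Sigma\le C(m^*+\delta n)$, where $m^*$ counts the $k<m$ with $d_k\le K$. For these $k$ the time $\sigma_k$ is clear.

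By (8), $t_n\le T$ with probability $1-\varepsilon_n$. If $\sigma_m\le t_n<\sigma_{m+1}$, then

$$
n\le\Sigma+d_m\le2\Sigma+W_m\le C_3(m^*+\delta n).
$$

Taking $\delta=1/(2C_3)$ proves (10).

Consider now the chance that the tracer escapes for good. Let $\zeta$ be the first time at which a label starting in $\Pi$ is inspected. We show that

$$
P(\zeta=\infty)\ge c,\qquad P(u\le\zeta<\infty)\le\varepsilon_u.\tag{13}
$$

Let $Z_t$ be the position of a given label and $Z_t^1$ its abscissa. Before its first inspection, the label is pushed to the right only at $R_t+e_1$, where its leftward jump is blocked. This adds at most $\theta$ to the growth rate of $e^{\theta Z^1_t}$, but there the label is inspected at rate $p_{e_1}$. For $0\le\theta\le\min(1,p_{e_1})$ we thus have

$$
E[e^{\theta(Z_t^1-Z_0^1)};\text{ not yet inspected}]\le e^{C\theta^2t},
$$

and consequently

$$
P\big(Z_t^1-Z_0^1\ge\phi(t)/2,\ \text{not yet inspected}\big)\le\varepsilon_t.\tag{14}
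$$

Apply this to the labels from the larger set $\Pi'=\{x\ne0:x_1\le K+|x|^{1/2}\}$. On the event in (8), an inspection at time $t$ takes place at abscissa at least $4\phi(t)-1$ and within $Ct$ of the origin. The $O(t^2)$ labels starting within $C't$ are covered by (14). For large $C'$, the others are covered by a Poisson bound on their numbers of jumps. Integrating the rate of first inspections, we find that with probability $1-\varepsilon_u$ no label from $\Pi'$ is first inspected after time $u$.

This gives the second part of (13). It also gives an $L_0$ such that, with probability at least $1/2$, no label from $\Pi'\cap\{|x|>L_0\}$ is ever inspected.

Take a box of radius $L\gg L_0$. With probability at least $c$, the following happens during $[0,1]$: the tracer makes no attempt, no bond leaving the box rings, and the inner clocks carry the $\Pi$-labels of the box into $\Pi'\cap\{|x|>L_0\}$. There is room for them because $\Pi'\setminus\Pi$ is infinite. A $\Pi$-label at $x$ outside the box needs $c|x|^{1/2}$ jumps to leave $\Pi'$, so for large $L$, with conditional probability at least $1/2$, none does. At time 1 the process starts afresh, which proves the first part of (13).

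We combine (10) and (13) through successive trials, a device familiar for walks in random environments [9,13]. Given $s\ge0$, start a trial at the first clear time $t\ge s$. It fails when a label that was in $R_t+\Pi$ at time $t$ is inspected, and the next trial starts at the first clear time from then on. Let $\tau_s$ be the start of the first trial that never fails.

Until it fails, a trial is an independent copy of the process started at time 0. The evolution after $\tau_s$, seen from $R_{\tau_s}$, is therefore independent of the earlier history and has the law

$$
Q=P(\,\cdot\mid\zeta=\infty).
$$

Define the size of a failed trial as one plus its duration plus its number of attempts. By (13), $E[e^{c'\psi(\text{size})};\text{ failure}]\le1-c$ for small $c'$. Truncate the sizes at $n$ and apply the exponential Markov inequality with parameter $c'/\ln^2(n+2)$. It follows that the total size of the failed trials exceeds $n$ with probability $\varepsilon_n$.

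Every clear time in $[s,\tau_s)$ lies in a failed trial. Hence, for $n\ge\max(s,2)$, at most $Cn$ clear times $\sigma_k$ precede $\tau_s$, with probability $1-\varepsilon_n$. Compare this with (10) for a large multiple of $n$, and recall that every $\omega_i=0$ produces a hop. We obtain, with probability $1-\varepsilon_n$,

$$
\tau_s\le Cn\ln n,\qquad J_{\tau_s}+N_{\tau_s}\le Cn.\tag{15}
$$

All moments of these variables are thus bounded by powers of $2+s$.

We do not need a sequence of independent cycles. It suffices to cut the same process at two different times. For a functional $\Phi$ of the history up to $\tau$, write

$$
\overline\Phi=E\Phi(\tau_{s_0})-E\Phi(\tau_0).
$$

By (8) and (15), we can fix $s_0$ so that $\overline\tau\ge1$ and $\overline X\ge1$.

Split $\int_0^\infty e^{-zt}Ee^{-iq\cdot R_t}dt$ once at $\tau_0$ and once at $\tau_{s_0}$, and equate the results. Wherever the denominator is nonzero,

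$$
g(z,q):=\int_0^\infty e^{-zt}E_Qe^{-iq\cdot R_t}dt
=\frac{\overline{\int_0^\tau e^{-zt-iq\cdot R_t}dt}}{\overline{1-e^{-z\tau-iq\cdot R_\tau}}}.\tag{16}
$$

The numerator and denominator are even in $q_2$ and have bounded derivatives of every order for $z\ge0$. Differentiation at $q=0$ shows that the last two limits in (1) exist, with $V=\overline X/\overline\tau\ge c$ and $2D_\perp=\overline{Y^2}/\overline\tau$. By (1), $D_\perp\ge0$. Until Eq. (22), $V$ and $D=1+D_\perp$ refer to the given $\kappa$.

The same cutting applies to the profile. By (4),

$$
H(z,x):=\int_0^\infty e^{-zt}h_t(x)\,dt=I_s(z,x)+E[e^{-z\tau_s}]\,H_Q(z,x).
$$

Here $I_s$ is the contribution of the disclosures $i\le N_{\tau_s}$, and $H_Q$ is the transform of (4) under $Q$. For a label starting anywhere in $\Pi$, (8) and (14) give

$$
Q(Z_t-R_t=x)\le\varepsilon_t\quad\text{for }t\ge|x|^2,\tag{17}
$$

so $I_s$ converges as $z\to0$. Eliminating $H_Q$ between $s=0$ and $s=s_0$, we find that $h(x)$ exists and equals $[I_{s_0}(0,x)-I_0(0,x)]/\overline\tau$. Separating the times before and after $\tau$,

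$$
h(x)=h^0(x)+\sum_{v\in\Pi}m(v)\,G_v(x),\tag{18}
$$

where

$$
\begin{gathered}
\overline\tau\,h^0(x)=\overline{\textstyle\sum_i(\omega_i-\rho)\int_0^\tau\chi_i(t,x)\,dt},\qquad
\overline\tau\,m(v)=\overline{\textstyle\sum_i(\omega_i-\rho)\chi_i(\tau,v)},\\
G_v(x)=\int_0^\infty e^{-\kappa t}\,Q(Z_t-R_t=x)\,dt\le C|x|^2,\qquad Z_0=v .
\end{gathered}
$$

By (15), the sums of $|m|$ and $|h^0|$ outside the box of radius $\ell^2$ are $\varepsilon_\ell$.

When $\kappa=0$, the source $m$ has zero total mass. Indeed, $\omega_i$ is independent of $T_i$, so $E\sum_i(\omega_i-\rho)e^{-zT_i}=0$. Splitting this sum at $\tau_s$ shows that

$$
E\sum_{i\le N_{\tau_s}}(\omega_i-\rho)e^{-zT_i}\Big/Ee^{-z\tau_s}
$$

does not depend on $s$. Letting $z\to0$ gives $\sum_vm(v)=0$.

In $G_v$ the label and the tracer still share bond clocks. We now show that this dependence is negligible after a large time $\ell$.

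Build a second system by resampling the clocks in the region $\mathcal R$ of bonds whose two ends have abscissa at most $2\phi(t)$, for $t\ge\ell$. The two tracers agree until a label that has visited $\{x_1\le2\phi(t)\}$ at some time $t\ge\ell$ becomes adjacent to the tracer. On the event in (8), the first such encounter at time $t$ requires a flow line to travel a distance $\phi(t)$ and end within $Ct$ of the origin. By (5), the tracers agree forever with probability $1-\varepsilon_\ell$.

Continue $Z$ from time $\ell$ by a flow line that uses the original clocks in $\mathcal R$ and new, independent clocks elsewhere. Its increments form a simple random walk $S$ independent of the second system. On $\{\zeta>\ell\}$, (14) gives $Z_\ell^1\le\phi(\ell)$, up to probability $\varepsilon_\ell$. Up to the same probability, the line then stays below $2\phi(t)-1$ and coincides with $Z$.

By (13), the law of the path $Z-R$ under $Q$ is therefore within $\varepsilon_\ell$, in total variation, of its law under $P(\cdot\mid\zeta>\ell)$ with $Z$ continued independently after time $\ell$.

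Cut the latter process at $\tau_\ell$, and define

$$
\begin{gathered}
\pi_v(w)=E\big[e^{-\kappa\tau_\ell};\ Z_\ell+S_{\tau_\ell-\ell}-R_{\tau_\ell}=w\ \big|\ \zeta>\ell\big],\\
G(x)=\int_0^\infty e^{-\kappa t}\,Q(S_t-R_t=x)\,dt,
\end{gathered}
$$

with $S$ independent of the tracer in both expressions. If $|v|\le\ell^2$, then by (15) the relative position stays within $2\ell^2$ up to time $\tau_\ell$, with probability $1-\varepsilon_\ell$. The bound (17) also holds for the modified process and disposes of times beyond $|x|^2$. Consequently, for $|x|\ge\ell^3$,

$$
h(x)=\sum_w\mu(w)\,G(x-w)+|x|^2\varepsilon_\ell,\qquad
\mu(w)=\mathbf 1_{|w|\le2\ell^2}\sum_{|v|\le\ell^2}m(v)\pi_v(w).\tag{19}
$$

The measure $\mu$ is even in $w_2$ and has bounded total variation. Put

$$
M_0=\sum_w\mu(w),\qquad M_1=\sum_w w_1\mu(w),\qquad M_2=\tfrac12\sum_w w_2^2\mu(w).
$$

At $\kappa=0$ we have $M_0=\varepsilon_\ell$.

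We also need to know how these coefficients depend on $\rho$ and $\kappa$. Replace $\tau_s$, for $s=0,s_0,\ell$, by the start of the first trial that lasts a time $\ell$. Discard the histories in which finding that trial takes longer than $\ell^2$, or more than $C\ell$ hops or disclosures. By (13) and (15), this changes each of

$$
\overline\tau,\quad\overline X,\quad\overline{Y^2},\quad P(\zeta=\infty),\quad\overline\tau\,m(v),\quad P(\zeta=\infty)\,\pi_v(w)\tag{20}
$$

by $\varepsilon_\ell$.

The truncated variables are bounded by $\ell^C$. They involve only $C\ell$ of the $\omega_i$, and the refresh clocks of those values over a time $\ell^2$. Their expectations are therefore polynomials in $\rho$, bounded for complex $\rho$ by $\ell^C(|\rho|+|1-\rho|)^{C\ell}$. For real $\rho$, their first two $\kappa$-derivatives are at most $\ell^C$.

Thus $V,D,M_1,M_2$ differ from their values at $\kappa=0$ by $O(\kappa\ell^C)+\varepsilon_\ell$. Likewise $M_0=\kappa M_0'+O(\kappa^2\ell^C)+\varepsilon_\ell$, where $M_0'=O(\ell^C)$ is independent of $\kappa$.

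We can now evaluate (19) at $x=(-n,y)$, for $n\ge\ell^3$ and $\kappa n\le\ell$. The Fourier transform of $G$ is

$$
\hat G(q)=g(\kappa+4-2\cos q_1-2\cos q_2,\ q).
$$

It is smooth away from $q=0$. Put $\Omega=\kappa+iVq_1+Dq_2^2$, so that $|\Omega|$ is comparable to $\kappa+|q_1|+q_2^2$. Near $q=0$, by evenness in $q_2$, the numerator in (16) is $\overline\tau+O(|\Omega|)$ and the denominator is $\overline\tau\,\Omega+O(|\Omega|^2)$. Since $1/|\Omega|$ is locally integrable, $G$ is bounded and Fourier inversion is valid. At $\kappa=0$ one inserts a discount rate and removes it by dominated convergence.

Changing $\mu(0)$ by $\varepsilon_\ell$, we may assume $|M_0|\le\kappa\ell^C$. Taylor's formula then gives $\hat\mu\hat G=f_0+f_1$ near $q=0$, where

$$
f_0=\frac{M_0+iM_1q_1-M_2q_2^2}{\Omega}
=\frac{M_1}{V}+\frac{(M_0-\kappa M_1/V)-(M_2+DM_1/V)\,q_2^2}{\Omega},\tag{21}
$$

and $|\partial_{q_1}^jf_1|\le\ell^C|\Omega|^{1-j}$ for $j\le3$.

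Cut the integral of $f_1$ smoothly at $|q_1|+q_2^2\approx1/n$. The inner region has area $O(n^{-3/2})$ and contributes $O(\ell^Cn^{-5/2})$. In the outer region, three integrations by parts in $q_1$ give the same bound. Away from the origin, $\hat\mu\hat G$ on the torus and $f_0$ on $\mathbb R^2$ have integrable third $q_1$-derivatives, and each contributes $O(\ell^Cn^{-3})$.

It remains to invert $f_0$ on $\mathbb R^2$. The constant in (21) contributes nothing for $n>0$, and the inverse transform of $1/\Omega$ is

$$
\Gamma(n,y)=(4\pi DVn)^{-1/2}\exp\Big(-\frac{\kappa n}{V}-\frac{Vy^2}{4Dn}\Big).
$$

Replacing $V,D,M_1,M_2$ by their values at $\kappa=0$, we arrive at

$$
h(-n,y)=(a_\ell\,\partial_y^2+\kappa a_\ell')\,\Gamma+O(\ell^Cn^{-5/2})+|x|^2\varepsilon_\ell,\tag{22}
$$

with $a_\ell=M_2+DM_1/V$ and $a'_\ell=M_0'-M_1/V$.

The left side does not depend on $\ell$. Compare $\ell$ with $\ell+1$ at $y=0$ and $n=\lceil e^{c'\psi(\ell)}\rceil$, with $c'$ small, first for $\kappa=0$ and then for $\kappa=1/n$. The successive differences of $a_\ell$ and $a'_\ell$ are found to be $\varepsilon_\ell$. Hence $a_\ell=a+\varepsilon_\ell$ and $a'_\ell=a'+\varepsilon_\ell$ for some constants $a,a'$.

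The choice $\ell=\lceil\ln^2n\rceil$ now yields (2) for $|y|\le n^2$ and $\kappa n\le\ln^2n$, with

$$
A=\frac{aV}{2D\sqrt{4\pi DV}},\qquad A'=-\frac{a'}{\sqrt{4\pi DV}} .
$$

In the remaining ranges use (19) with $\ell=\lceil\ln^2|x|\rceil$. Except with exponentially small probability, $S-R$ needs a time $c|x|$ to reach $x$. By (8) it then lies to the left of $-3\phi(t)$, up to probability $\varepsilon_t$. Thus $h(x)$ is smaller than any power of $|x|$ when $x_1\ge-|x|^{1/2}$, which covers both the front and $|y|>n^2$. When $\kappa n>\ln^2n$, the factor $e^{-\kappa t}$ makes $h$ smaller than any power of $n$. The main term of (2) is equally small in these ranges, so (2) is proved.

We turn to the amplitude, and set $\kappa=0$. First we prove (3). Since $E|\omega_i-\rho|^p\le2\rho$ for $p\ge1$, Hölder's inequality and (15) put an extra factor $\rho^{49/50}$ into the bounds on $m$, $h^0$ and $I_s$. The steps leading to (22) are linear in these quantities. Together with (17), this gives, for $x=(-n,0)$ and small $z$,

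$$
zH(z,x)=-An^{-3/2}+\rho^{49/50}\,O(n^{-2}+zn^4).\tag{23}
$$

On the other hand, given the clocks, the sum in (4) involves at most as many $\omega_i$ as there are attempts before $t$. Expanding in $\rho$ gives

$$
h_t=\rho u_t+O\big(\rho^2(1+t)^3\big).
$$

Here $1+u_t(x)$ is the probability of finding a single bath particle at $R_t+x$, summed over its starting sites. Its relative position jumps by $e$ at rate $r_e=1+p_{-e}$, except that jumps to the origin are suppressed.

Let $G^*$ be the resolvent kernel of this walk at parameter $z$, and let $\tilde u=z\int_0^\infty e^{-zt}u_t\,dt$. The uniform density fails to be stationary only at $\pm e_1$, where it produces the sources $\pm V_0$. Therefore

$$
\tilde u(x)=V_0\,[G^*(e_1,x)-G^*(-e_1,x)].
$$

Because $G^*(v,x)\le G^*(x,x)$, we have $\tilde u(e_1)\ge0\ge\tilde u(-e_1)$. The suppressed fluxes $j_e=r_{-e}[1+\tilde u(e)]$ thus obey

$$
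j_e\ge0,\qquad j_{e_1}-j_{-e_1}\ge V_0.\tag{24}
$$

They are bounded uniformly in $z$, since the walk is transient.

With the convention $u_t(0)=-1$, the function $\tilde u$ is also the convolution of $\sum_ej_e(\delta_e-\delta_0)-z\delta_0$ with the resolvent of the unrestricted walk. That resolvent has Fourier transform $[z+\sum_er_e(1-e^{iq\cdot e})]^{-1}$.

The calculation following (21) therefore applies, with $z,V_0,D_0$ in place of $\kappa,V,D$. By (24), the coefficient $M_2+D_0M_1/V_0$ is at least $D_0$. For $z=n^{-6}$ we get

$$
\tilde u(-n,0)\le-\frac14\Big(\frac{V_0}{\pi D_0}\Big)^{1/2}n^{-3/2}+O(n^{-5/2}).
$$

Insert this in $zH=\rho\tilde u+O(\rho^2z^{-3})$ and compare with (23) at $n=\lceil\rho^{-1/20}\rceil$. All errors are $o(\rho n^{-3/2})$, which proves (3).

Lastly, we pass from low coverage to all coverages. The argument is of Bernstein–Beurling type: sufficiently fast approximation by analytic functions implies quasi-analyticity [14].

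The function $\tilde a(\rho)=\overline\tau\,\overline X\,P(\zeta=\infty)\,a$ has the same zeros as $A$. Since $D/V=(\overline\tau+\overline{Y^2}/2)/\overline X$, the same multiple of $a_\ell$ is a sum of at most $\ell^C$ triple products of the quantities (20), with coefficients at most $\ell^C$. Hence $\tilde a=P_\ell+\varepsilon_\ell$ on $(0,\rho_0]$, where the $P_\ell$ are polynomials satisfying

$$
|P_\ell(\rho)|\le\ell^C(|\rho|+|1-\rho|)^{C\ell}\qquad(\rho\in\mathbb C).
$$

Fix a compact subinterval of $(0,\rho_0)$, on which constants may now depend. Near it, $|\rho|+|1-\rho|\le1+C(\operatorname{Im}\rho)^2$. On a disc of radius $\eta/\ln\ell$ centered in the interval, $P_{\ell+1}-P_\ell$ is therefore bounded by $\ell^Ce^{C\eta^2\psi(\ell)}$. On the real diameter it is $\varepsilon_\ell$.

By the two-constants theorem, an analytic function bounded by $B$ on a disc and by $B'\le B$ on a diameter is bounded by $B^{1-\alpha}B'^{\alpha}$ on the concentric disc of half the radius, with an absolute constant $\alpha>0$. For small $\eta$, our difference is thus $\varepsilon_\ell$ on the smaller disc. Cauchy's inequalities show that $\tilde a$ is smooth and that, for $j\ge2$,

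$$
|\tilde a^{(j)}|\le C^{j}\,j!\sum_{\ell\ge3}(\ln\ell)^je^{-c\psi(\ell)}\le(C'j\ln j)^j .
$$

The last step follows by splitting the sum at $\ell=j^2$.

Because $\sum_j1/(j\ln j)$ diverges, the Denjoy–Carleman theorem [14] applies: a function with these bounds that vanishes at one point together with all its derivatives vanishes identically. By Rolle's theorem, an accumulation point of zeros would be such a point. Eq. (3) excludes identical vanishing, and also excludes zeros near $\rho=0$. Since $\rho_0<1$ was arbitrary, $A$ has finitely many zeros in every interval $(0,\rho_0]$. This completes the proof.

Formula (2) has a simple interpretation. A source of nonzero mass would leave a trail of height $n^{-1/2}$, but conservation and reflection symmetry cancel it and cost one more power of $n$. For $\kappa=0$ and $A>0$, the leading term is a trough inside the parabola $y^2=2Dn/V$, flanked by two ridges that carry exactly the missing mass. The width contains the true diffusivity $D_\perp$, where the decoupled equations of Ref. [1] have the mean transverse hopping rate $\gamma[1-\rho-h(e_2)]$. For small $\kappa>0$, the algebraic law holds in the range $1\ll n\ll V/\kappa$, as anticipated in Ref. [1], and (2) gives the crossover function.

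To conclude, we have established the shape of the wake of a driven tracer for every force and every coverage below one, without closing the hierarchy of correlations. In a closed layer the bound $O(n^{-3/2})$ always holds, and for each force the exponent $3/2$ is attained outside an at most discrete set of coverages. We expect that $A>0$ throughout, but have proved this sign only at low coverage. The coefficients are expressed through expectations for the many-body process and are not evaluated in closed form.
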